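\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{empt}[prop]{}
\newtheorem{dfn}[prop]{Definition}
\newtheorem*{nota*}{Notation}
\numberwithin{equation}{prop}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Mss}{\mathcal{M}^{\mathrm{ss}}}
\newcommand{\pH}{{}^{p}\!H}

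\begin{document}

\title{Weight-monodromy and phantom motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the weight-monodromy conjecture, in $\ell$-adic and in $p$-adic cohomology, and the independence of $\ell$ of the Weil--Deligne representations, for every finite-dimensional Chow motive over a $p$-adic field. We show that these conjectures hold for all smooth projective varieties over $p$-adic fields if every complex Chow motive without cohomology is zero. The key input is a positivity theorem deduced from the Hard Lefschetz Theorem.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Q_p$ and let $M$ be a Chow motive over $K$ with rational coefficients, for instance the motive $h(X)$ of a smooth projective variety. For every prime $v$, the group $H^i(M_{\overline K},\Q_v)$ defines a Weil--Deligne representation $\WD^i_v(M)$; when $v=p$ one uses Fontaine's functor $D_{\mathrm{pst}}$. It carries a weight filtration, defined by Frobenius, and a monodromy operator $N$. This paper is about the following two conjectures.
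\begin{itemize}
\item[(WM$_v$)] For all $i$ and all $r\geq0$, the map $N^r\colon \gr^W_{i+r}\WD^i_v(M)\to\gr^W_{i-r}\WD^i_v(M)$ is bijective (Deligne \cite{Del71} for $v\neq p$, Jannsen \cite{Jan89} for $v=p$).
\item[(Ind)] For all $i$ and all $\sigma$ in the Weil group $W_K$, the trace of $\sigma$ on $\WD^i_v(M)$ is a rational number independent of $v$ (Serre \cite{Ser70}, Fontaine \cite{Fon94}).
\end{itemize}
Together they imply that the Frobenius-semisimplifications of the $\WD^i_v(M)$ form a compatible system, monodromy included \cite[1.4]{TY}.

Let $b_+$ and $b_-$ be the sums of the even and of the odd Betti numbers of $M$. Let $\lambda$ be the rectangular partition with $b_++1$ rows and $b_-+1$ columns. The Schur functor $S_\lambda$ kills the cohomology of $M$. So the Chow motive $S_\lambda M$ is either zero or a \emph{phantom}, i.e.\ a nonzero motive without cohomology.

\begin{thmA}
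If $S_\lambda M=0$, then $M$ satisfies \textup{(WM$_v$)} for every prime $v$, including $v=p$, and it satisfies \textup{(Ind)}.
\end{thmA}

A Chow motive over $K$ vanishes if it vanishes over $\C\simeq\overline K$, and a finite-dimensional motive is never a phantom \cite[\S7]{Kim}. This gives:

\begin{cor*}
\begin{enumerate}
\item The conjectures \textup{(WM$_v$)} and \textup{(Ind)} hold for $M$ if $M_\C$ is finite-dimensional in the sense of Kimura and O'Sullivan.
\item If there are no phantom Chow motives over $\C$, they hold for all smooth projective varieties over all $p$-adic fields.
\end{enumerate}
\end{cor*}

The hypothesis of the second part is the conservativity conjecture for Chow motives. It is a statement about complex varieties, in which no prime number appears. Our method also gives a criterion on the special fiber, where a hypothesis at one prime yields the conclusion at all primes.

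\begin{thmB}
Let $X$ be the generic fiber of a projective strictly semistable $\mathcal O_K$-scheme. Suppose that, for one prime $v_0$, homological and numerical equivalence agree on the products of two geometric strata of the special fiber. Then $h(X)$ satisfies \textup{(WM$_v$)} for every $v$, and \textup{(Ind)}.
\end{thmB}

We do not prove the two conjectures unconditionally. The motives that we know to be finite-dimensional are of abelian type, and for those (WM$_v$) is classical. What Theorem A shows is that any counterexample to either conjecture produces an explicit phantom over $\C$.

The weight-monodromy conjecture is known in dimension at most two \cite{RZ,dJ,Mok}, for $p$-adically uniformized varieties \cite{Ito}, for complete intersections in toric varieties \cite{Sch,BKV} and in abelian varieties \cite{Wea}, and for hyper-K\"ahler varieties \cite{IZ}. The analogue of (Ind) for the alternating sum over $i$ is known \cite{Och,SaT}. The closest earlier result is that of M.~Saito \cite{SaM00}, who deduced the weight-monodromy conjecture from the standard conjectures in characteristic $p$, including the one of Hodge type. Theorem A assumes nothing in characteristic $p$, and Theorem B assumes no positivity.

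The proof has two ingredients. The first is that the Hard Lefschetz Theorem over $\overline{\mathbb F}_p$ (\cite{Del80} in $\ell$-adic cohomology; \cite{KM} and, with coefficients, \cite{Car} in $p$-adic cohomology) implies a positivity property of Andr\'e's motivated cycles \cite{And}. This lets us run the Hodge-theoretic argument of M.~Saito, Deligne, Guill\'en and Navarro Aznar \cite{SaM88,GN} on the weight spectral sequence, but only modulo correspondences of norm zero. The second ingredient controls this loss. The numerical weight complex can only have too much cohomology, and since it depends monoidally on $M$, the equation $S_\lambda M=0$ bounds its size. Conservativity was combined with weight complexes, for other purposes, by Bondarko \cite{Bon18}.

The paper is organized as follows. The first chapter proves the positivity theorem. The second identifies the weight complex of a semistable scheme and develops its Hodge theory. The third proves the weight-monodromy statements, and the last one treats the independence of $v$.

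\begin{nota*}
We write $k_0$ for the residue field of $K$ and $\DM(-)$ for constructible \'etale motives with rational coefficients. Motives are cohomological: $h(X)$ is the direct image of the unit $\one$, and $M\langle j\rangle:=M(j)[2j]$. On varieties over $\overline k_0$, we denote by $H_v$ the $v$-adic \'etale cohomology if $v\neq p$ and the rational crystalline cohomology if $v=p$, with scalars extended to an algebraic closure. The symbol $\equiv$ denotes numerical equivalence.

We often use the following consequence of \cite{KM}: over $k_0$, the trace of an algebraic correspondence on each single group $H^q_v$ is an intersection number independent of $v$. In particular, a numerically trivial endomorphism of a Chow motive over $k_0$ acts nilpotently on $H_v$.
\end{nota*}

\section{Positivity from the Hard Lefschetz Theorem}

In this chapter, varieties are smooth and projective over an algebraically closed field. They may be disconnected, and formulas are then read on each component. We fix a Weil cohomology $H$ in the sense of \cite{Kle}, which satisfies the weak and the hard Lefschetz theorems. Its coefficient field $F$ is algebraically closed of characteristic zero, and Tate twists are trivialized. Algebraic classes have rational coefficients.

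\begin{empt}[The Hodge form]\label{form}
Let $X$ be a variety of dimension $n$ with an ample class $L$. Let $(L,\mathsf h,\Lambda)$ be the $\mathfrak{sl}_2$-triple with $\mathsf h=i-n$ on $H^i(X)$, and put $w=e^Le^{-\Lambda}e^L$. Let $P^i(X)$ be the primitive part. For $x\in P^i(X)$, put $s=n-i$ and $x_j=L^jx/j!$. Then
$$\Lambda x_j=(s-j+1)x_{j-1},\qquad wx_j=(-1)^jx_{s-j}.$$
With $\epsilon_i=(-1)^{i(i-1)/2}$, we set
$$\langle x,y\rangle=\epsilon_i\int_X x\cdot wy\qquad(x,y\in H^i(X)),$$
and we declare distinct degrees to be orthogonal. We write $\|x\|^2=\langle x,x\rangle\in F$.

This form is nondegenerate and $(-1)^i$-symmetric on $H^i$. The Lefschetz decomposition is orthogonal, $\langle x_j,y_j\rangle=\binom sj\langle x,y\rangle$ for primitive $x,y$, and $w$ is an isometry. On a product, polarized by the sum of the two classes, we have $w=w\otimes w$ and $\langle x\otimes y,x'\otimes y'\rangle=\langle x,x'\rangle\langle y,y'\rangle$.
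\end{empt}

\begin{dfn}\label{cone}
Consider a variety $W$ of pure dimension $e+1\geq1$, a finite-dimensional subspace $V\subset\mathrm{Pic}(W)_\Q$ containing an ample class, classes $0\neq\gamma\in H^e(W)$ and $\theta\in H^{e+2}(W)$, and a linear map $\chi\colon V\to F$, such that
$$D\gamma=\chi(D)\theta\quad\text{and}\quad D\theta=0\qquad\text{for all }D\in V.$$
The image under $\chi$ of the set of ample classes of $V$ is called a \emph{cone}.
\end{dfn}

By Hard Lefschetz, $\theta\neq0$ and a cone $C$ does not contain $0$. A cone is stable under addition and under multiplication by $\Q_{>0}$. If $z\in F^\times$, then $zC$ is a cone. If $c,c'\in C$, then $c-\eta c'\in C$ for all small rational $\eta>0$.

\begin{lemm}\label{meet}
Two cones which meet are contained in a third one.
\end{lemm}

\begin{proof}
Take two sets of data as in \ref{cone}, the second one being denoted with primes. Let $A\in V$ and $A'\in V'$ be ample with $\chi(A)=\chi'(A')=a$. After scaling, $A+A'$ is the class of a smooth hyperplane section $j\colon Y\hookrightarrow W\times W'$, of dimension $e+e'+1$. By weak Lefschetz, $\gamma''=j^*(\gamma\otimes\gamma')$ is nonzero and $j_*$ is bijective in degrees $\geq e+e'+2$. Define $\theta''$ by $j_*\theta''=a\,\theta\otimes\theta'$. For $D\in V$ and $D'\in V'$ we have
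$$(A+A')(D+D')(\gamma\otimes\gamma')=a\bigl(\chi(D)+\chi'(D')\bigr)\,\theta\otimes\theta',\qquad (D+D')(\theta\otimes\theta')=0.$$
Hence $(D+D')\gamma''=(\chi(D)+\chi'(D'))\theta''$ and $(D+D')\theta''=0$. We obtain a cone containing $C+C'$. Finally $C+C'$ contains $C$, because $c=(c-\eta a)+\eta a$, and likewise it contains $C'$.
\end{proof}

\begin{prop}\label{realpoint}
Let $S$ be the union of the cones containing $1$. Then $B=S-S$ is a $\Q$-subalgebra of $F$, and there is a ring homomorphism $\phi\colon B\to\R$.
\end{prop}

\begin{proof}
The case $W=\PP^1$ shows that $\Q_{>0}\subset S$. Lemma \ref{meet} gives $S+S\subset S$. Let $C\ni 1,u$ and $C'\ni1,u'$ be cones. The cone $uC'$ meets $C$ at $u$, so some cone contains both $1$ and $uu'$. Thus $S\cdot S\subset S$, and $B$ is a $\Q$-algebra. Moreover $0\notin S$, so that $S\cap\Q=\Q_{>0}$. For $u\in S$, both $1-\eta u$ and $u-\eta$ lie in $S$ when $\eta>0$ is small.

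The rest is the classical argument for archimedean semirings \cite{Kri}. The function $b\mapsto\inf\{q\in\Q: q-b\in S\}$ is finite and sublinear on $B$. By Hahn--Banach, the set $\Sigma$ of $\Q$-linear maps $\phi\colon B\to\R$ with $\phi(1)=1$ and $\phi(S)\geq0$ is nonempty. It is convex and compact, so it has an extreme point $\phi$. Let $u\in S$ be such that $1-u\in S$. Then $0<\phi(u)<1$, and $\phi$ is a convex combination of $\phi(u\,\cdot)/\phi(u)$ and $\phi((1-u)\,\cdot)/\phi(1-u)$, which lie in $\Sigma$. Hence $\phi(ub)=\phi(u)\phi(b)$ for all $b$. Such elements $u$ span $B$.
\end{proof}

We fix such a $\phi$. The next two statements produce elements of $B$.

\begin{lemm}\label{pm}
Let $W\to\PP^1$ be a smooth morphism, $h$ the class of a fiber, and $\omega$ a relatively ample class. Let $u\in F$. If there are nonzero classes $\gamma_\pm\in H^{\dim W-1}(W)$ with $\omega\gamma_\pm=\pm u\,h\gamma_\pm$, then $u\in B$.
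\end{lemm}

\begin{proof}
Choose $c\in\Q_{>0}$ such that $\omega+ch$ is ample. By Hard Lefschetz $h\gamma_\pm\neq0$, so $\gamma_\pm$ has nonzero restriction to a fiber. On $W\times_{\PP^1}W$, the class $\gamma=p_1^*\gamma_+\cdot p_2^*\gamma_-$ is therefore nonzero, by the K\"unneth formula for the fiber. Put $D_i=p_i^*(\omega+ch)$ and $\theta=h\gamma$. Since $h^2=0$, we have
$$D_1\gamma=(c+u)\theta,\qquad D_2\gamma=(c-u)\theta,\qquad D_1\theta=D_2\theta=0.$$
The class $D_1+D_2$ is ample. We get a cone which contains $2c$, hence $1$, and which contains $2c+\eta u$ for small $\eta$.
\end{proof}

\begin{prop}\label{eigen}
Let $Z$ be a connected variety with an ample class $L$, and let $\Gamma$ be an algebraic class of dimension $i$ on $Z$. Polarize $Z_m=Z\times\PP^m$ by $L_m=L+t$, where $t$ is the hyperplane class. Define an endomorphism $T$ of $P^i(Z_m)$ by
$$\langle Ty,y'\rangle=\int_{Z_m}\Gamma\, t^m\,y\,y'.$$
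For all large $m$, if $u$ and $-u$ are both eigenvalues of $T$, then $u\in B$.
\end{prop}

\begin{proof}
Let $c$ be the codimension of $\Gamma$, and put $r=c+m+1$. Then $P^i(Z_m)$ is the kernel of $L_m^r$ on $H^i(Z_m)$.

a) We first construct a vector bundle. Globally generated bundles generate $K_0(Z)$. So there are finitely many exact sequences $0\to\mathcal K_\nu\to\mathcal O_Z^{\,r_\nu}\to\mathcal G_\nu\to0$ such that the rational span of the $\ch(\mathcal G_\nu)$ contains all the classes $L^j\Gamma$. Assume that $r\geq\sum r_\nu$. For integers $n_\nu$, consider on $Z_m\times\PP^1$ the bundle of rank $r$
$$\E=\bigoplus_\nu\bigl(\mathcal G_\nu\boxtimes\mathcal O_{\PP^1}(n_\nu)\oplus\mathcal K_\nu\bigr)\oplus\mathcal O^{\,r-\sum r_\nu}.$$
Let $W=\PP(\E)$, with tautological class $\zeta$. The fibers of $W\to\PP^1$ do not depend on the $n_\nu$. So we can fix $\rho\in\Q_{>0}$, before choosing the $n_\nu$, such that $\omega=\zeta+\rho L_m$ is ample relative to $\PP^1$.

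We have $\ch(\E)=r+h\xi$ with $\xi=\sum n_\nu\ch(\mathcal G_\nu)$. As $h^2=0$, this gives $c_{j+1}(\E)=(-1)^jj!\,h\,\xi_j$, where $\xi_j$ is the component of codimension $j$. Hence we can choose the $n_\nu$ so that, for some integer $a>0$,
$$c(\E)=1+a\,h\,\Gamma\,(1-\rho L)^m.$$
For $z\in F$, put $\alpha=\rho L_m+zh$. Then
\begin{equation}\label{top}
\sum_jc_j(\E)\,\alpha^{r-j}=\rho^rL_m^r+h\bigl(rz\rho^{r-1}L_m^{r-1}+a\rho^m\,\Gamma t^m\bigr).
\end{equation}

b) Let $y_0$ be an eigenvector of $T$ with eigenvalue $u$. Put $\kappa=\epsilon_i\,a\rho^{m-r+1}/r!\in\Q^\times$ and $z=-\kappa u$. Then the product of $y_0$ with the bracket in \eqref{top} pairs to zero with $P^i(Z_m)$. By Poincar\'e duality it lies in $L_m^rH^{i-2}(Z_m)$. So \eqref{top} kills a nonzero class $y=y_0+hy_1\in H^i(Z_m\times\PP^1)$.

We now argue as Bloch and Gieseker do in \cite{BG}. Let $P(x)=\sum(-1)^jc_j(\E)x^{r-j}$, so that $P(\zeta)=0$ and $P(-\alpha)y=0$. Write $P(x)-P(-\alpha)=(x+\alpha)R(x)$, with $R$ monic of degree $r-1$. The class $\gamma=R(\zeta)y$ is nonzero, it has degree $i+2r-2=\dim W-1$, and $(\zeta+\alpha)\gamma=0$. This means that $\omega\gamma=\kappa u\,h\gamma$. The same applies to $-u$, and Lemma \ref{pm} concludes.
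\end{proof}

\begin{prop}\label{alg}
If $\beta,\beta'$ are algebraic classes on a polarized variety $X$, then $\langle\beta,\beta'\rangle\in B$ and $\phi(\|\beta\|^2)\geq0$.
\end{prop}

\begin{proof}
We may assume that $X$ is connected of dimension $n$, and that $\beta=\beta'$ has pure dimension $a$. Write $w^{-1}\beta=\sum_j\beta_j$ with $\beta_j\in L^jP^{2a-2j}(X)$, so that $\|\beta\|^2=\sum\|\beta_j\|^2$. We show by induction on $a$ that every $\|\beta_j\|^2$ lies in $B$ and that $\phi(\|\beta\|^2)\geq0$. The case $a=0$ is clear. Let $a\geq1$. The induction hypothesis for $L\beta$ gives $\|\beta_j\|^2\in B$ for $j\geq1$.

a) Let $Q$ be a smooth quadric of dimension $2a$, and let $e$ be the difference of the classes of its two rulings. The class $e$ is killed by the hyperplane class, $\int e^2=2(-1)^a$, and $\int e\,z\,z'=0$ whenever $z$ and $z'$ have positive degrees. We apply \ref{eigen} to $Z=X\times Q$, $\Gamma=\beta\otimes e$ and $i=2a$. For $y\in P^{2a}(Z_m)$, let $\mu(y)$ be the integral of $\beta y$ over $X\times\mathrm{pt}\times\mathrm{pt}$, and $\nu(y)$ the integral of $ey$ over $\mathrm{pt}\times Q\times\mathrm{pt}$. The K\"unneth formula gives
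$$\langle Ty,y'\rangle=\mu(y)\nu(y')+\nu(y)\mu(y').$$

Let $\mu^\sharp,\nu^\sharp\in P^{2a}(Z_m)$ be the classes which represent $\mu$ and $\nu$. The pull-back of $e$ to $Z_m$ is primitive, and
$$\langle y,e\rangle=(-1)^a\frac{\int_XL^n}{n!\,m!}\,\nu(y).$$
So $\nu^\sharp$ is a rational multiple of $e$, we have $\|\nu^\sharp\|^2\in\Q_{>0}$, and $\langle\mu^\sharp,\nu^\sharp\rangle=0$. Hence $T\nu^\sharp=\|\nu^\sharp\|^2\mu^\sharp$ and $T\mu^\sharp=\|\mu^\sharp\|^2\nu^\sharp$. If $\|\mu^\sharp\|^2\neq0$, both square roots of $\|\mu^\sharp\|^2\|\nu^\sharp\|^2$ are eigenvalues of $T$, so they lie in $B$. In all cases, for $m$ large,
\begin{equation}\label{mu}
\|\mu^\sharp\|^2\in B\quad\text{and}\quad\phi(\|\mu^\sharp\|^2)\geq0.
\end{equation}

b) It remains to compute $\|\mu^\sharp\|^2$. Put $m'=2a+m$. The class of a point of $Q\times\PP^m$ is a rational multiple of $w(1)$. So $\mu^\sharp$ is a nonzero rational multiple of the primitive projection of $\sum_j\beta_j\otimes1$. The terms of this sum lie in mutually orthogonal $\mathfrak{sl}_2$-submodules.

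Write $\beta_j=x_j$ with $x$ primitive, as in \ref{form}, and put $s=n-2a+2j$. Let $z_l$ be the divided powers of the polarization of $Q\times\PP^m$. The primitive projection of $x_j\otimes1$ is a multiple of
$$\sum_{l=0}^j(-1)^l\binom{s-j+l}{l}\binom{m'}{l}^{-1}x_{j-l}\otimes z_l.$$
Its norm is therefore $\tau_j(m')\,\|\beta_j\|^2\|1\|^2$, where
$$\tau_j(m')^{-1}=\sum_{l=0}^j\binom{s-j+l}{l}^2\binom s{j-l}\binom sj^{-1}\binom{m'}l^{-1}.$$
Thus $\|\mu^\sharp\|^2$ is a positive rational multiple of $\sum_j\tau_j(m')\|\beta_j\|^2$. Since $\tau_0=1$, \eqref{mu} shows that $\|\beta_0\|^2\in B$. Since $\tau_j(m')\to1$ as $m\to\infty$, it also shows that $\phi(\|\beta\|^2)\geq0$.
\end{proof}

\begin{empt}[Motivated maps]\label{mot}
An even linear map $f\colon H(X)\to H(Y)$ is given by a class $[f]\in H(X\times Y)$, and we call $f$ algebraic if $[f]$ is. Let $f^\dagger$ be the adjoint of $f$ for the Hodge forms. On decomposable classes one checks that
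\begin{equation}\label{HS}
\tr(f^\dagger g)=\langle[f],[g]\rangle,
\end{equation}
where $\tr$ is the ordinary trace, without signs.

Following \cite{And}, a class on $X$ is \emph{motivated} if it has the form $g(w\beta)$, where $\beta$ is an algebraic class on some polarized variety $Y$ and $g\colon H(Y)\to H(X)$ is algebraic. A map $f$ is motivated if $[f]$ is. Motivated classes contain the algebraic ones, and they are stable under sums, exterior products and algebraic maps. Hence motivated maps are stable under composition and preserve motivated classes.

The operator $w$ is its own transpose, so $w[f]=[wfw]$. Taking $f=1$ and $f=L$, we see that $w^2$ and $wLw=-\Lambda w^2$ are motivated. As $w^4=1$, it follows that $\Lambda$ is motivated. Then so are $\mathsf h$, the projectors onto the $H^i$, the operator $w$, and the adjoints of motivated maps.
\end{empt}

\begin{theo}\label{pos}
The trace of a motivated endomorphism lies in $B$. For every motivated map $f$, we have $\phi(\tr f^\dagger f)\geq0$.
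\end{theo}

\begin{proof}
A motivated class on a point has the form $\int\alpha\cdot w\beta$ with $\alpha,\beta$ algebraic, so it lies in $B$ by \ref{alg}. Hence the Hodge form of two motivated classes lies in $B$. By \eqref{HS}, it remains to prove that $\phi(\|x\|^2)\geq0$ for a motivated class $x=g(w\beta)$.

We have $w\beta=f^\dagger(1)$ for some algebraic map $f\colon H(Y)\to F$. Add a point to $Y$, on which $f=1$ and $g=0$. Then $\phi(\|[f]\|^2)\geq1$ by \ref{alg}. For $n\geq2$, consider the algebraic map
$$G=\sum_{j=1}^nf^{\otimes(j-1)}\otimes g\otimes f^{\otimes(n-j)}\colon H(Y^n)\to H(X).$$
Expanding $\tr(GG^\dagger)$ gives
$$\|[G]\|^2=n\,\|[f]\|^{2(n-2)}\Bigl(\|[f]\|^2\|[g]\|^2+(n-1)\|x\|^2\Bigr).$$
By \ref{alg}, the image of this number under $\phi$ is nonnegative. We conclude by letting $n\to\infty$.
\end{proof}

\section{The weight complex of a semistable scheme}

\begin{empt}[Nearby cycles]\label{psi}
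Let $\Mss(K)$ be the category of Chow motives over $K$ which are direct summands of some $h(X')\langle j\rangle$, where $X'$ is the generic fiber of an equidimensional projective strictly semistable $\mathcal O_K$-scheme. It is stable under sums and tensor products, and every Chow motive over $K$ belongs to it after a finite extension of $K$ (\cite[6.5]{dJ}, \cite[\S1]{SaT}). We fix a uniformizer of $K$ and use the following results.
\begin{enumerate}
\item Unipotent nearby cycles give a symmetric monoidal functor $\Psi\colon\Mss(K)\to\DM(k_0)$, with a natural morphism $N\colon\Psi\to\Psi(-1)$. They commute with unramified extensions (\cite[\S\S10--11]{Ayo}, \cite[\S4]{BGV}).
\item Let $\mathcal X'$ be projective and strictly semistable, with fibers $j\colon X'\to\mathcal X'$ and $i\colon Y\to\mathcal X'$. Then $\Psi h(X')$ is the direct image of a motive $\Upsilon\in\DM(Y)$. There is a triangle
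$$i^*j_*\one\to\Upsilon\xrightarrow{\,N\,}\Upsilon(-1)\to,$$
and $N$ is nilpotent. The $\ell$-adic realization of $(\Upsilon,N)$ is $R\Psi\Q_\ell$ with the logarithm of its monodromy \cite[\S\S10--11]{Ayo}.
\item For every $v$, the cohomology $H^i_v(\Psi M)$, with its Frobenius and with $N$, is the representation $\WD^i_v(M)$, on which inertia acts trivially. For $v\neq p$ this follows from \cite{Ayo}. For $v=p$, this cohomology is Hyodo--Kato cohomology by \cite[\S1.5 and \S4]{BGV}, and one applies the comparison theorem of \cite{Tsu,Bei}.
\item The weight complex functor $t$ of \cite{Bon10}, from $\DM(k_0)$ to the bounded homotopy category of Chow motives over $k_0$, is symmetric monoidal \cite{Aok}.
\end{enumerate}

Let $C=t\Psi M$. The weight spectral sequence has $E_1^{n,q}=H^q_v(C^n)$, which is pure of weight $q$. So it degenerates at $E_2$, and
\begin{equation}\label{ss}
\gr^W_q\WD^{n+q}_v(M)=H^n\bigl(H^q_v(C^\bullet)\bigr),
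\end{equation}
compatibly with Frobenius and $N$. Thus (WM$_v$) says that $N^r\colon E_2^{-r,i+r}\to E_2^{r,i-r}$ is bijective.
\end{empt}

\begin{empt}[Steenbrink's complex]\label{steen}
Let $\mathcal X'$ be as above, of relative dimension $\delta$. Let $Y^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of components of $Y$. The connected components of the $Y^{(m)}$ are called \emph{strata}. Let $\rho$ be the alternating sum of the restriction maps from $Y^{(m)}$ to $Y^{(m+1)}$, and let $\rho'$ be its transpose, an alternating sum of Gysin maps. Put
$$E^n=\bigoplus_{a,b\geq0,\ b-a=n}h(Y^{(a+b)})\langle-a\rangle.$$
The differential is $d=\rho+\rho'$, where $\rho$ sends the summand $(a,b)$ to $(a,b+1)$ and $\rho'$ sends it to $(a-1,b)$. The operator $N$ is the identity from $(a,b)$ to $(a-1,b+1)$. Both $\rho'$ and $N$ are zero when $a=0$.
\end{empt}

A computation of the following kind is sketched in \cite[\S5]{BGV}. We give a proof, since we need the operator $N$.

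\begin{prop}\label{wc}
Suppose that the strata are geometrically connected. There is a homotopy equivalence between $t\Psi h(X')$ and $E^\bullet$ under which $t(N)$ corresponds to $N$, up to a map of the form $dk+k'd$.
\end{prop}

\begin{proof}
a) For a stratum $Z$, denote by $\one_Z\in\DM(Y)$ the direct image of the unit of $Z$. Let $\mathcal H$ be the category of finite sums of the objects $\one_Z\langle j\rangle$. Let $c$ be the codimension of $Z\cap Z'$ in $Z'$. By purity,
\begin{equation}\label{hom}
\mathrm{Hom}(\one_Z,\one_{Z'}\langle j\rangle)=CH^{j-c}(Z\cap Z')_\Q,\qquad \mathrm{Hom}(\one_Z,\one_{Z'}\langle j\rangle[m])=0\quad(m>0).
\end{equation}
In particular, the generators of $\mathcal H$ have endomorphism ring $\Q$. So $\mathcal H$ is idempotent complete, and it is the heart of a bounded weight structure on the thick subcategory $\mathcal T$ that it generates \cite[4.3.2]{Bon10}.

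By Mayer--Vietoris and absolute purity, $\one_Y$ and $i^!\one$ lie in $\mathcal T$. Hence so do $i^*j_*\one$ and the cones of the powers of $N$. As $N$ is nilpotent, $\Upsilon$ lies in $\mathcal T$.

b) Call an object of $\mathcal T$ perverse if its $\ell$-adic realization is, for a fixed $\ell\neq p$. Let $A\in\mathcal T$ be perverse, of weights $\geq w$. Choose a weight decomposition $Q\to A\to A'$, with $Q\in\mathcal H[w]$ and $A'$ of weights $\geq w+1$, such that $Q$ has as few indecomposable summands as possible. We claim that $Q$ and $A'$ are perverse.

Choose a weight decomposition $Q'\to A'\to A''$ with $Q'\in\mathcal H[w+1]$, and consider the composite $\partial\colon Q'[-1]\to Q$. Suppose that a component of $\partial$ between indecomposable summands is invertible. Then $Q$ has a nonzero direct summand which maps to zero in $A$. Removing it gives a smaller weight decomposition, which is impossible.

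The generators of $\mathcal H$ realize to shifted simple perverse sheaves. So a non-invertible map between generators induces zero on perverse cohomology, and hence so does $\partial$. Now $\pH^q(Q)$ is pure of weight $w+q$, whereas the cokernel of $\pH^{q-1}(Q')\to\pH^{q-1}(A')$ has weights $>w+q$. Therefore the boundary maps $\pH^{q-1}(A')\to\pH^q(Q)$ vanish, and the claim follows.

c) Apply b) repeatedly, starting from the perverse object $\Upsilon[\delta]$. We get a weight Postnikov tower whose pieces $Q_w$ are sums of objects $\one_Z(j)[\dim Z]$ with $\dim Z-2j=w$. Its realization is the weight filtration of $R\Psi\Q_\ell[\delta]$. The morphism $N$ extends to a morphism of towers.

By \eqref{hom}, the maps $N\colon Q_w\to Q_{w-2}(-1)$ are matrices of rational numbers. The boundary maps $Q_w\to Q_{w-1}[1]$ are matrices of rational multiples of restriction and Gysin maps, between a stratum and a stratum of codimension one in it. The $\ell$-adic realization is injective on such matrices.

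By \cite[\S2]{RZ} and \cite[\S2]{SaT}, these data become isomorphic over $\Q_\ell$ to the sheaf-theoretic version of \ref{steen}. The intertwiners between the two sets of data form a rational vector space. It contains an invertible element over $\Q_\ell$, hence also over $\Q$. We conclude by taking the direct image to $k_0$, which is weight-exact.
\end{proof}

\begin{empt}\label{setup}
Fix a prime $v$. We apply the first chapter to $H=H_v$, polarizing all the strata by one ample bundle on $\mathcal X'$. Put $\mathsf E=\bigoplus_nH_v(E^n)$, bigraded by $\mathsf E^{n,q}=H^q_v(E^n)$. This is the cohomology of a disjoint union of strata. Let $\A$ be its $\Q$-algebra of motivated endomorphisms.
\end{empt}

\begin{prop}\label{hodge}
Let $\varepsilon\in\A$ be an idempotent which preserves the bigrading. Suppose that $d\varepsilon=\varepsilon d=0$, and that $N\varepsilon-\varepsilon N=dk+k'd$ for some $k,k'\in\A$. Then
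$$(\varepsilon N\varepsilon)^r\colon\varepsilon\mathsf E^{-r,i+r}\to\varepsilon\mathsf E^{r,i-r}$$
is bijective for all $i$ and all $r\geq0$.
\end{prop}

\begin{proof}
a) Give the summand $(a,b)$ of $\mathsf E$ its Hodge form multiplied by $b!/a!$, and let $\dagger$ now denote the adjoint for the orthogonal sum of these forms. Write $xe_{a,b}$ for the class $x$ placed in the summand $(a,b)$. The operators $N$ and $N^\dagger$ generate a copy of $\mathfrak{sl}_2$ which commutes with the one generated by $L$. It acts with weight $b-a$ on the summand $(a,b)$, and its Weyl element is
$$w_N(xe_{a,b})=(-1)^b\frac{b!}{a!}\,xe_{b,a}.$$
For the unscaled Hodge forms, the adjoint of $\rho$ is $w^{-1}\rho'w$. That of $\rho'$ is $-w^{-1}\rho w$, because $\epsilon_{q+2}=-\epsilon_q$. Taking the scaling into account, we find
$$\rho^\dagger(ye_{a,b+1})=(b+1)\,(w^{-1}\rho'wy)\,e_{a,b},\qquad \rho'^{\,\dagger}(ye_{a-1,b})=-a\,(w^{-1}\rho wy)\,e_{a,b}.$$
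With $\mathsf w=w\,w_N$, these two formulas say that $d^\dagger=-\mathsf w^{-1}d\,\mathsf w$.

We now follow \cite[\S4]{GN}. Let $V_j$ be the irreducible representation of $\mathfrak{sl}_2$ of highest weight $j$. The operator $d$ commutes with $L$ and $N$ and has weight $(1,1)$. So it generates in $\mathrm{End}(\mathsf E)$ a quotient of $V_1\boxtimes V_1$, which contains $d^\dagger$. The anticommutator defines an equivariant map
$$\mathrm{Sym}^2(V_1\boxtimes V_1)=(V_2\boxtimes V_2)\oplus(V_0\boxtimes V_0)\to\mathrm{End}(\mathsf E).$$
It kills the first summand, since $d^2=0$. Hence $\Delta=dd^\dagger+d^\dagger d$ commutes with $N$ and $N^\dagger$.

b) Extend $\tau=\phi\circ\tr$ linearly to $\A\otimes_\Q\R$. By Theorem \ref{pos}, applied block by block, the symmetric form $\tau(f^\dagger g)$ is positive semidefinite. Its kernel is a two-sided ideal stable under $\dagger$. Let $\mathsf V$ be the quotient algebra. The Gram determinant of more than $\dim\mathrm{End}(\mathsf E)$ elements of $\A$ vanishes in $B$, and hence in $\R$. So $\mathsf V$ is a finite-dimensional Euclidean space, in which the image of $\A$ is dense.

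Let $\A$ act on $\mathsf V$ by left multiplication. Then $\dagger$ becomes the Euclidean adjoint, and $\mathsf V$ is a bigraded complex. Its cohomology is identified with $\ker\Delta$, which is stable under $N$ and $N^\dagger$ by a). Therefore $N^r$ is a bijection between the parts of bidegrees $(-r,i+r)$ and $(r,i-r)$ of $H(\mathsf V,d)$.

The element $\varepsilon$ acts on $H(\mathsf V,d)$ as an idempotent commuting with $N$. Its image is $\varepsilon\mathsf V$, on which $N$ acts as $\varepsilon N\varepsilon$. Let $\varepsilon_-$ and $\varepsilon_+$ be the components of $\varepsilon$ in the two bidegrees above, and put $f=(\varepsilon N\varepsilon)^r\varepsilon_-$. We have shown that $f\colon\varepsilon_-\mathsf V\to\varepsilon_+\mathsf V$ is bijective. So there is $g\in\varepsilon_-\mathsf V$ with $fg=\varepsilon_+$ and $gf=\varepsilon_-$ in $\mathsf V$.

c) We get $\tau(\varepsilon_-)=\tau(\varepsilon_+)$, which means that $\varepsilon_-\mathsf E$ and $\varepsilon_+\mathsf E$ have the same dimension. Choose elements $g_\nu\in\varepsilon_-\A$ whose images in $\mathsf V$ converge to $g$. The determinant of $g_\nu f$ on $\varepsilon_-\mathsf E$ is a fixed rational polynomial in the traces of the powers of $g_\nu f$. So it lies in $B$, and its image under $\phi$ tends to $1$. It is therefore nonzero for large $\nu$. Hence $f$ is injective on $\varepsilon_-\mathsf E$, and thus bijective onto $\varepsilon_+\mathsf E$.
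\end{proof}

\section{Split motives and the weight-monodromy conjecture}

\begin{empt}\label{e}
Let $M\in\Mss(K)$ and $C=t\Psi M$. Numerical motives form a semisimple abelian category \cite{Jan92}. So there is a graded map $k\colon C\to C[-1]$ with
$$k^2\equiv0,\qquad dkd\equiv d,\qquad kdk\equiv k.$$
The chain map $D=dk+kd$ satisfies $D^2\equiv D$ and $dD\equiv Dd\equiv d$. In particular $D^2-D$ acts nilpotently on $H_v(C)=\bigoplus_nH_v(C^n)$. Let $\nu$ be the dimension of this space, which does not depend on $v$, and put
$$e=(1-D^\nu)^\nu.$$
This chain map is homotopic to the identity. It satisfies $e\equiv1-D$, so that $de\equiv ed\equiv0$. For every $v$, it acts on $H_v(C)$ as the projector onto the generalized kernel of $D$.

Thus $U_v=eH_v(C)$ is a subcomplex with the same cohomology as $H_v(C)$. Grade it by the parity of $n+q$. By \eqref{ss}, its cohomology has even and odd parts of dimensions $b_+$ and $b_-$. The dimension of $U_v$ is a sum of traces of $e$, so it does not depend on $v$. It is the total dimension of the cohomology of $C$ computed in numerical motives. Hence it does not depend on the choices, and it is unchanged by unramified extensions of $K$.
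\end{empt}

\begin{dfn}
The motive $M\in\Mss(K)$ is \emph{split} if $\dim U_v=b_++b_-$.
\end{dfn}

By \ref{e}, the motive $M$ is split if and only if $de=ed=0$ on $H_v(C)$ for one prime $v$. In that case the same holds for all $v$. This is where we use that the Betti numbers in characteristic zero are independent of $v$.

\begin{theo}\label{splitWM}
A split motive satisfies \textup{(WM$_v$)} for every prime $v$.
\end{theo}

\begin{proof}
After a twist and an unramified extension, we may assume that $M$ is a direct summand of $h(X')$, with $X'$ as in \ref{wc}. We get chain maps $u\colon C\to E^\bullet$ and $s\colon E^\bullet\to C$ such that $su$ is homotopic to the identity. Let $\varepsilon\in\A$ be the realization of $ues$. Since $de=ed=0$ on $H_v(C)$, we have $d\varepsilon=\varepsilon d=0$. For the same reason $e(su-1)e=0$ on $H_v(C)$, so that $\varepsilon^2=\varepsilon$.

The map $ues$ is homotopic to $us$, which comes from an endomorphism of $h(X')$. By the naturality of $N$ and by \ref{wc}, the commutator $N\varepsilon-\varepsilon N$ has the form $dk+k'd$ with $k,k'$ algebraic. Finally, $\varepsilon\mathsf E$ maps isomorphically onto the $E_2$-term of $M$, viewed as a direct summand of that of $h(X')$, and $N$ acts on it by $\varepsilon N\varepsilon$. The theorem now follows from Proposition \ref{hodge} and \eqref{ss}.
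\end{proof}

\begin{theo}\label{schur}
If $M\in\Mss(K)$ satisfies $S_\lambda M=0$, then $M$ is split.
\end{theo}

\begin{proof}
Let $m=(b_++1)(b_-+1)$, and let $\pi\in\Q[\mathfrak S_m]$ be the central idempotent attached to $\lambda$. By hypothesis, $\pi$ is zero on $M^{\otimes m}$. The functor $t\Psi$ is symmetric monoidal, so $\pi$ is null-homotopic on $C^{\otimes m}$, say $\pi=dk+kd$.

Numerically trivial morphisms form a tensor ideal, and $de\equiv ed\equiv0$. Hence
$$e^{\otimes m}\,\pi\,e^{\otimes m}=e^{\otimes m}(dk+kd)\,e^{\otimes m}\equiv0.$$
So this correspondence acts nilpotently on $H_v(C)^{\otimes m}$. It also acts as the projector onto $\pi\,U_v^{\otimes m}$. Therefore $S_\lambda$ kills the super vector space $U_v$.

A Schur functor kills a super vector space of dimension $(m_+|m_-)$ if and only if its diagram contains the box in row $m_++1$ and column $m_-+1$ \cite[1.9]{Del02}. For $U_v$ this gives $m_+\leq b_+$ and $m_-\leq b_-$. The opposite inequalities hold by \ref{e}.
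\end{proof}

\begin{coro}\label{WMA}
Let $M$ be a Chow motive over $K$ with $S_\lambda M=0$. Then $M$ satisfies \textup{(WM$_v$)} for every $v$.
\end{coro}

\begin{proof}
We may replace $K$ by a finite extension and assume that $M\in\Mss(K)$. Then we apply \ref{schur} and \ref{splitWM}.
\end{proof}

\section{Independence of the prime}

The degree of an element of $W_K$ is normalized so that a geometric Frobenius has degree $1$.

\begin{lemm}\label{tr}
Let $M\in\Mss(K)$ be split, and let $\sigma\in W_K$ have degree $m>0$. Then the trace of $\sigma$ on $\WD^i_v(M)$ is rational and independent of $v$.
\end{lemm}

\begin{proof}
Let $\mathrm{Fr}$ be the Frobenius endomorphism of Chow motives over $k_0$. The complex $U_v$ has zero differential, so \eqref{ss} shows that the trace in question is
$$\sum_{n+q=i}\tr\bigl(\mathrm{Fr}^m\circ e\mid H^q_v(C^n)\bigr).$$
The correspondence $\mathrm{Fr}^m\circ e$ is algebraic and does not depend on $v$. We conclude by \cite{KM}.
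\end{proof}

\begin{lemm}\label{field}
Let $M$ be a Chow motive over $K$, and let $\sigma\in W_K$ have positive degree. There is a finite extension $K_1/K$ such that $\sigma\in W_{K_1}$ and $M_{K_1}\in\Mss(K_1)$.
\end{lemm}

\begin{proof}
Choose a finite Galois extension $K'/K$ with $M_{K'}\in\Mss(K')$. Let $K''$ be the maximal unramified extension of $K'$, and let $K_1\subset K''$ be the fixed field of $\sigma$. The closed subgroup of $\mathrm{Gal}(K''/K)$ generated by $\sigma$ is open, and it meets the inertia subgroup trivially. So $K_1/K$ is finite, and $K'K_1$ is unramified over both $K'$ and $K_1$.

It follows that a strictly semistable scheme over $\mathcal O_{K'}$ remains so over $\mathcal O_{K'K_1}$, and that it is then also strictly semistable as a scheme over $\mathcal O_{K_1}$. Finally, $M_{K_1}$ is a direct summand of the direct image of $M_{K'K_1}$.
\end{proof}

\begin{empt}[Proof of Theorem A]\label{pfA}
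The first assertion is Corollary \ref{WMA}. Let $\sigma\in W_K$ have positive degree, and choose $K_1$ as in \ref{field}. The motive $M_{K_1}$ is split by \ref{schur}. By \ref{tr}, the trace of $\sigma$ on $\WD^i_v(M)$ is rational and independent of $v$.

In particular, the characteristic polynomial of an element $\Phi$ of degree $1$ is rational and independent of $v$. By Cayley--Hamilton, $\Phi^{-m}$ acts as a rational polynomial in $\Phi$ which does not depend on $v$. Any $\sigma\in W_K$ can be written as $(\sigma\Phi^m)\Phi^{-m}$ with $\sigma\Phi^m$ of positive degree. So (Ind) holds for all $\sigma$. \qed
\end{empt}

\begin{empt}[Proof of Theorem B]
To check that $h(X)$ is split, we may pass to an unramified extension and assume that the strata are geometrically connected. By \ref{wc}, we can then take $C=E^\bullet$. The map $de=ed$ is a matrix of numerically trivial correspondences between strata. By hypothesis it is zero on $H_{v_0}(C)$, so $h(X)$ is split. Theorem \ref{splitWM} gives (WM$_v$) for every $v$. Lemma \ref{tr} and the last paragraph of \ref{pfA} give (Ind). \qed
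\end{empt}

\begin{coro}
Let $X$ be as in Theorem B. If the geometric strata of the special fiber have Chow motives of abelian type, for instance if they are dominated by products of curves, then $h(X)$ satisfies \textup{(WM$_v$)} for every $v$, and \textup{(Ind)}.
\end{coro}

\begin{proof}
The motives of all the products of two strata are direct summands of twists of the motive of a single abelian variety over $\overline k_0$. By Clozel \cite{Clo}, homological and numerical equivalence agree on this abelian variety for some prime $v_0$.
\end{proof}

For this last corollary, positivity could also be drawn from the recent proof of the Hodge standard conjecture for abelian varieties \cite{OAI}, which we have not used.

\begin{thebibliography}{SaM00}
\small

\bibitem[And96]{And} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem[Aok20]{Aok} K.~Aoki, \emph{The weight complex functor is symmetric monoidal}, Adv. Math. 368 (2020).

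\bibitem[Ayo14]{Ayo} J.~Ayoub, \emph{La r\'ealisation \'etale et les op\'erations de Grothendieck}, Ann. Sci. \'ENS 47 (2014).

\bibitem[Bei13]{Bei} A.~Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).

\bibitem[BGV]{BGV} F.~Binda, M.~Gallauer, A.~Vezzani, \emph{Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.

\bibitem[BKV]{BKV} F.~Binda, H.~Kato, A.~Vezzani, \emph{On the $p$-adic weight-monodromy conjecture for complete intersections in toric varieties}, arXiv:2207.00369.

\bibitem[BG71]{BG} S.~Bloch, D.~Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. 12 (1971).

\bibitem[Bon10]{Bon10} M.~Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes}, J. K-Theory 6 (2010).

\bibitem[Bon18]{Bon18} M.~Bondarko, \emph{Conservativity of realizations implies that numerical motives are Kimura-finite and motivic zeta functions are rational}, arXiv:1807.10791.

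\bibitem[Car13]{Car} D.~Caro, \emph{Hard Lefschetz Theorem in $p$-adic cohomology}, arXiv preprint (2013).

\bibitem[Clo99]{Clo} L.~Clozel, \emph{Equivalence num\'erique et \'equivalence cohomologique pour les vari\'et\'es ab\'eliennes sur les corps finis}, Ann. of Math. 150 (1999).

\bibitem[dJ96]{dJ} A.~J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge I}, Actes du Congr\`es international des math\'ematiciens (Nice, 1970).

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Del02]{Del02} P.~Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2 (2002).

\bibitem[Fon94]{Fon94} J.-M. Fontaine, \emph{Repr\'esentations $\ell$-adiques potentiellement semi-stables}, Ast\'erisque 223 (1994).

\bibitem[GN90]{GN} F.~Guill\'en, V.~Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. 61 (1990).

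\bibitem[IZ26]{IZ} K.~Ito, H.~Zou, \emph{Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.

\bibitem[Ito05]{Ito} T.~Ito, \emph{Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. 159 (2005).

\bibitem[Jan89]{Jan89} U.~Jannsen, \emph{On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}, in: Galois groups over $\Q$, MSRI Publ. 16 (1989).

\bibitem[Jan92]{Jan92} U.~Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. 107 (1992).

\bibitem[KM74]{KM} N.~Katz, W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Kim05]{Kim} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).

\bibitem[Kle94]{Kle} S.~Kleiman, \emph{The standard conjectures}, in: Motives, Proc. Sympos. Pure Math. 55.1 (1994).

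\bibitem[Kri64]{Kri} J.-L. Krivine, \emph{Anneaux pr\'eordonn\'es}, J. Analyse Math. 12 (1964).

\bibitem[Mok93]{Mok} A.~Mokrane, \emph{La suite spectrale des poids en cohomologie de Hyodo--Kato}, Duke Math. J. 72 (1993).

\bibitem[Och99]{Och} T.~Ochiai, \emph{$\ell$-independence of the trace of monodromy}, Math. Ann. 315 (1999).

\bibitem[OAI26]{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint (2026), github.com/openai/math.

\bibitem[RZ82]{RZ} M.~Rapoport, T.~Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten}, Invent. Math. 68 (1982).

\bibitem[SaM88]{SaM88} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem[SaM00]{SaM00} M.~Saito, \emph{Monodromy filtration and positivity}, arXiv:math/0006162.

\bibitem[SaT03]{SaT} T.~Saito, \emph{Weight spectral sequences and independence of $\ell$}, J. Inst. Math. Jussieu 2 (2003).

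\bibitem[Sch12]{Sch} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[Ser70]{Ser70} J.-P. Serre, \emph{Facteurs locaux des fonctions z\^eta des vari\'et\'es alg\'ebriques}, S\'em. Delange--Pisot--Poitou 11 (1969/70).

\bibitem[TY07]{TY} R.~Taylor, T.~Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).

\bibitem[Tsu99]{Tsu} T.~Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).

\bibitem[Wea23]{Wea} P.~Wear, \emph{Perfectoid covers of abelian varieties and the weight-monodromy conjecture}, arXiv:2303.05610.

\end{thebibliography}

\end{document}
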